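\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\epsilon}{\varepsilon}
\let\phi\varphi
\newcommand{\R}{\mathbb R}
\newcommand{\s}{\mathrm{scal}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Metrics without mean convex fill-ins]{Riemannian metrics without mean convex fill-ins of nonnegative scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every conformal class on every closed manifold of dimension at least two contains metrics that are not induced on the boundary of any compact manifold with nonnegative scalar curvature and nonnegative mean curvature. This answers a question of P.~Miao. No spin or orientability assumption is made, and the result includes the $2$-sphere, where the boundary Dirac operator gives no obstruction. Such metrics can be obtained by changing any given metric on an arbitrarily small open set. As an application, we find Bartnik data of positive mean curvature on the sphere that have no asymptotically flat extension of nonnegative scalar curvature at all.
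\end{abstract}
\maketitle

\section{Introduction}

The way in which the scalar curvature of a manifold restricts the geometry of its boundary has received much attention. Let $(M^{n+1},g)$ be compact with $\s_g\geq 0$, and let $H$ be the mean curvature of $\Sigma=\partial M$, normalized so that the Euclidean unit ball has $H=n$. In \cite{HMZ}, O.~Hijazi, S.~Montiel and X.~Zhang showed that, if $M$ is spin and $H\geq 0$, then the lowest nonnegative Dirac eigenvalue of $\Sigma$ obeys
\begin{equation}\label{hmz}
\lambda_1\geq \tfrac12\inf_\Sigma H .
\end{equation}
N.~Gro{\ss}e and R.~Nakad \cite{GN} carried this over to $\mathrm{Spin}^c$ manifolds with noncompact boundary, see also \cite{BB}. They stressed that \eqref{hmz} is an obstruction to filling in prescribed boundary data with nonnegative scalar curvature. Further obstructions of this kind bound the minimum or the integral of $H$ in terms of the boundary metric (see \cite{ST,MM,SWW,Mi21,Ba,FHH,WW} and references therein).

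These results say that $H$ cannot be large. On the other hand, Y.~Shi, W.~Wang and G.~Wei \cite{SWW} proved that every metric on $\partial M$ extends to a metric of positive scalar curvature on $M$, and their extensions have $H<0$. This led P.~Miao \cite[Question 2]{Mi21} to ask: {\it Is every metric on a closed null-bordant manifold induced on the boundary of some compact manifold with $\s\geq 0$ and $H>0$?} The topology of the fill-in is not prescribed.

By \eqref{hmz}, a metric with harmonic spinors has no spin fill-in of this kind. Harmonic spinors were used by S.~Cecchini, S.~Hirsch and R.~Zeidler \cite{CHZ} to give a negative answer within the class of spin fill-ins, for $n\geq3$ and $n\equiv 0,1,3,7 \bmod 8$. This argument says nothing about fill-ins that are not spin. It also says nothing about $S^2$, or about the round conformal class of $S^n$, where harmonic spinors do not exist.

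In this paper, we answer Miao's question in the negative for every closed manifold of dimension $n\geq 2$, in every conformal class, and for arbitrary fill-ins. The main difficulty is that the geometry of a fill-in is uncontrolled, even very close to its boundary. We show that a suitable conformal factor would force the fill-in to behave like an insulator: functions on the boundary would extend to it at almost no cost. We then show that nonnegative scalar curvature forbids insulators.

To state the latter fact, let $(X,g)$ be a closed Riemannian manifold and let $F$ be a Lipschitz function on a compact set $E\subset X$. We set
\[
e_g(F,E)=\inf_{\tilde F}\int_{X\setminus E}\Big(\sqrt{1+|d\tilde F|_g^2}-1\Big)\,dv_g ,
\]
where $\tilde F$ runs through the Lipschitz extensions of $F$ to $X$. Let $g_0$ be the Euclidean metric on the box $K=[-4,4]^n\times[0,4]$.

\begin{theorem}\label{wall}
For each $n\geq2$ there are $\delta>0$, $\ell\in\mathbb N$ and $F^0,\dots,F^n\in C_c^\infty((-2,2)^{n+1})$ with the following property. Let $(X^{n+1},g)$ be closed with $\s_g\geq0$, and let $K$ be smoothly embedded in $X$ with $\|g-g_0\|_{C^\ell(K)}\leq\delta$. Then $e_g(F^j,K)\geq\delta$ for some $j$.
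\end{theorem}

The functions $F^j$ vanish near all faces of $K$ except the bottom one. Thus the theorem says that $X$ cannot look as if it ended at this face. Its proof uses graphs of prescribed mean curvature and the scalar curvature identity of R.~Schoen and S.-T.~Yau \cite{SY81}. Such graphs, combined with conformal deformations, were recently used by G.~Wang and Y.~Zhang \cite{WZ} to obtain weighted Hessian bounds in their proof of the stability of the positive mass theorem. In our situation there is no small mass, and we have to show that the weights do not vanish on the bottom face of $K$.

We call a metric on a closed connected manifold $\Sigma$ {\it fillable} if it is induced on a boundary component of some compact manifold with $\s\geq0$ and with $H\geq0$ on the whole boundary. Our main result is

\begin{theorem}\label{main}
Let $(\Sigma^n,\gamma)$ be a closed connected Riemannian manifold with $n\geq2$.
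\begin{itemize}
\item[(i)] For every nonempty open set $U\subset\Sigma$ there is $w\in C_c^\infty(U)$, $w\leq0$, such that $e^{2w}\gamma$ is not fillable.
\item[(ii)] There is an open and dense set $\mathcal O\subset C^0(\Sigma)$ with the following property. For each $f\in\mathcal O$ there is $\epsilon>0$ such that $e^{2Tf'}\gamma$ is not fillable whenever $f'$ is smooth, $\|f'-f\|_{C^0}<\epsilon$ and $T>1/\epsilon$.
\end{itemize}
\end{theorem}

Cutting along a hypersurface, we see that these metrics are not induced on any two-sided embedded minimal hypersurface of a closed manifold with $\s\geq0$. On the sphere, we can also allow a definite amount of negative mean curvature.

\begin{theorem}\label{sphere}
Let $\gamma$ be the unit round metric on $S^n$, $n\geq2$, and let $0<\alpha<n$. There is $w\in C^\infty(S^n)$, supported in any prescribed nonempty open set, such that no compact or asymptotically flat manifold with $\s\geq0$ has boundary $(S^n,e^{2w}\gamma)$ and $H\geq-\alpha e^{-w}$.
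\end{theorem}

Here $H$ refers to the normal pointing out of the manifold. In the usual convention for extensions, the theorem says that the Bartnik data $(S^n,e^{2w}\gamma,H_0)$ with $0<H_0\leq\alpha e^{-w}$ have no asymptotically flat extension with $\s\geq0$, whatever topology and horizons are allowed. Hence no version of the Bartnik mass \cite{Bk} is defined for them. See \cite[Section 3]{AJ} for the extension problem for boundary data.

The only global input on scalar curvature is Theorem \ref{geroch}, which is classical for $n\leq6$. It is recalled in Section \ref{prelim} together with the other preliminaries. In Section \ref{traces} we study boundary values of limits of ground states of the conformal Laplacian. Theorem \ref{wall} is proved in Section \ref{extension}. In Section \ref{factors} we introduce the conformal factors that produce insulators, and in Section \ref{proofs} we deduce Theorems \ref{main} and \ref{sphere}.

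\section{Notations and preliminaries}\label{prelim}

In this section, we collect the facts on conformal changes, gluing and graphs that we need. Throughout, $n\geq2$, $m=n+1$ and $p=\frac{2n}{n-1}$. We pass to subsequences without changing notation. Constants $c,C>0$ never depend on the index $i$ of a sequence.

\medskip
\paragraph{\bf The conformal Laplacian.}
For a compact manifold $(M^m,g)$ with outer unit normal $\nu$ we set $L_g=-\frac{4n}{n-1}\Delta_g+\s_g$ and
\[
Q_g(\phi)=\int_M\Big(\tfrac{4n}{n-1}|d\phi|^2+\s_g\,\phi^2\Big)dv_g+2\int_{\partial M}H_g\,\phi^2\,d\sigma_g .
\]
If $\hat g=z^{4/(n-1)}g$, then $Q_{\hat g}(\phi)=Q_g(z\phi)$ and
\begin{equation}\label{conf}
\begin{aligned}
\s_{\hat g}&=z^{-\frac{n+3}{n-1}}L_gz, & H_{\hat g}&=z^{-\frac{n+1}{n-1}}(H_gz+p\,\partial_\nu z),\\
|dF|^2_{\hat g}\,dv_{\hat g}&=z^2|dF|_g^2\,dv_g,\qquad & d\sigma_{\hat g}&=z^p\,d\sigma_g .
\end{aligned}
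\end{equation}
If $Q_g$ is positive definite, it dominates a positive multiple of $\|\phi\|^2_{W^{1,2}}$. In this case a first eigenfunction gives a conformal metric of positive scalar curvature.

\medskip
\paragraph{\bf Gluing.}
The first lemma is due to Ch.~B\"ar and B.~Hanke.

\begin{lemma}[{\cite[Theorem 3.7]{BH}}]\label{bh}
Let $(M,g)$ be compact with $\s_g>0$. Let $S$ be a union of boundary components, with induced metric $\gamma$ and $H\geq0$. For every large $\Lambda$, the metric can be changed in a small neighbourhood of $S$, keeping $\s>0$, so that it equals $ds^2+(1-\Lambda s^2)\gamma$ near $S$, where $s$ is the distance to $S$.
\end{lemma}

Metrics of this form can be glued smoothly along isometric boundary components. We also need a version of gluing that controls $Q$.

\begin{lemma}\label{glue}
Let $X$ be the closed manifold obtained from compact manifolds $(M,g)$ and $(N,k)$ by an isometry of their boundaries. Assume that $H_g+H_k=0$ and that $Q=Q_g+Q_k$ is positive definite on $W^{1,2}(X)$. Then there is a smooth metric $g'$ on $X$, equal to $g\cup k$ outside any prescribed neighbourhood of the interface, with
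\[
\tfrac12(g\cup k)\leq g'\leq2(g\cup k)\qquad\text{and}\qquad Q_{g'}\geq\tfrac12Q .
\]
\end{lemma}

\begin{proof}
By \cite[Proposition 3.1]{Mi02} there are $C^2$ metrics $g_\epsilon$ that equal $g\cup k$ outside the $\epsilon$-neighbourhood of the interface, converge uniformly to $g\cup k$ as $\epsilon\to0$, and have scalar curvature bounded below independently of $\epsilon$. After a $C^2$-small change near the interface they are smooth. The H\"older and Sobolev inequalities give $Q_{g_\epsilon}(\phi)\geq Q(\phi)-o(1)\|\phi\|^2_{W^{1,2}}$. Since $Q(\phi)\geq c\|\phi\|^2_{W^{1,2}}$, the claim follows.
\end{proof}

The values of $z$ and $\partial_\nu z$ on $\partial M$ in \eqref{conf} can be prescribed freely. Hence, whenever the two boundary metrics are conformal, a conformal change of $g$ makes them equal and achieves $H_g+H_k=0$.

\medskip
\paragraph{\bf Connected sums with tori.}

\begin{theorem}\label{geroch}
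If $Y$ is a closed connected manifold of dimension $m\geq3$, then $T^m\#Y$ carries no metric of positive scalar curvature.
\end{theorem}

For orientable $Y$ this is proved in \cite{SY79} for $m\leq7$ and in \cite{SY22} in general. Another proof in all dimensions is given in \cite[Theorem A]{BZ}. The nonorientable case follows by passing to the orientation cover. We use the theorem through the following variant of results in \cite{Mi02,ST}, proved as in \cite{Mi21}.

\begin{lemma}\label{ball}
Let $(Y_i^m,g_i)$ be compact and connected with $\s_{g_i}\geq0$ and $\partial Y_i=S^n$. If the boundary metrics converge smoothly to the unit round metric, then $\limsup_i\min H_{g_i}\leq n$.
\end{lemma}

\begin{proof}
Suppose that $H_{g_i}\geq n+\kappa$ for some $\kappa>0$. Let $N$ be a large flat torus with an open unit ball removed. Choose metrics $k_i$ on $N$ that converge smoothly to the flat one and induce the same boundary metric as $g_i$. Then $H_{k_i}\to-n$. For large $i$ we get
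\[
Q_{g_i}(\phi)+Q_{k_i}(\phi)\geq\int_{Y_i}|d\phi|^2+\int_N\big(|d\phi|^2-o(1)\phi^2\big)+\kappa\int_{\partial N}\phi^2 ,
\]
and the right side is positive definite by the Poincar\'e inequality on $N$. We change $g_i$ by a conformal factor that equals $1$ on the boundary, so that Lemma \ref{glue} applies. This gives positive scalar curvature on $Y_i\cup N$, contrary to Theorem \ref{geroch}.
\end{proof}

\medskip
\paragraph{\bf Graphs of prescribed mean curvature.}
The next lemma is a simple case of the analysis of Jang's equation in \cite{SY81}.

\begin{lemma}\label{graph}
Let $(X^m,g)$ be closed with $\s_g\geq0$, let $h\in C^\infty(X)$ and let $\tau>0$. There is a smooth solution $u$ of
\[
\dv\frac{\nabla u}{\sqrt{1+|du|^2}}=h+\tau u .
\]
It satisfies $|\tau u|\leq\sup|h|$, and among Lipschitz functions it minimizes
\[
J(u)=\int_X\Big(\sqrt{1+|du|^2}-1+hu+\tfrac\tau2u^2\Big)dv_g .
\]
If $\tilde g=g+du^2$ and $A$ is the second fundamental form of the graph of $u$ in $X\times\R$, then
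\begin{equation}\label{stab}
Q_{\tilde g}(\phi)\geq\int_X\Big(2|d\phi|^2_{\tilde g}+\big(|A|^2-2|dh|_g\big)\phi^2\Big)dv_{\tilde g}.
\end{equation}
\end{lemma}

\begin{proof}
For a solution $u$, set $\rho=(1+|du|^2)^{-1/2}$ and $\mathfrak h=h+\tau u$, and let $\nu$ be the unit normal of the graph. The Jacobi equation for vertical translations and the Gauss equation read
\begin{align*}
\Delta_{\tilde g}\rho+\big(|A|^2+\Ric(\nu,\nu)\big)\rho&=-\rho^2\langle du,d\mathfrak h\rangle_g,\\
\s_{\tilde g}&=\s_g-2\Ric(\nu,\nu)+\mathfrak h^2-|A|^2 .
\end{align*}
The maximum principle gives $|\tau u|\leq\sup|h|$. At a minimum of $\rho$, the first equation gives $\tau\rho|du|^2\leq|dh|+|\Ric|$, which bounds $|du|$. Existence now follows by the continuity method, replacing $h$ by $\theta h$ with $\theta\in[0,1]$. The solution minimizes $J$ by convexity.

Since $\rho\langle du,d\mathfrak h\rangle\geq-|dh|$, the two equations imply
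\[
\s_{\tilde g}\geq|A|^2-2|dh|_g+2\rho^{-1}\Delta_{\tilde g}\rho .
\]
Integration by parts gives $\int\phi^2\rho^{-1}\Delta_{\tilde g}\rho\geq-\int|d\phi|^2_{\tilde g}$. As $\frac{4n}{n-1}\geq4$, we obtain \eqref{stab}.
\end{proof}

\section{Traces of limits of ground states}\label{traces}

In this section, we consider closed manifolds whose metrics converge on an open box and are arbitrary elsewhere. We show that they cannot impose a Dirichlet condition on a large part of a face of the box.

We write points of $\R^m$ as $(x,s)\in\R^n\times\R$ and set
\[
D=(-2,2)^n,\qquad\Omega=D\times(0,2),\qquad\Omega_\epsilon=D\times(\epsilon,2).
\]
We identify $D$ with the bottom face of $\Omega$. On $\Omega$ and $K$, the symbol $\nabla$ and integrals written without a measure are Euclidean. Fix $\chi\in C_c^\infty(\Omega_1)$ with $\chi\geq0$ and $\int\chi=1$. There is a constant $C_P=C_P(n)$ such that
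\begin{equation}\label{P1}
\int_{\Omega_\epsilon}\phi^2\leq C_P\Big(\int_{\Omega_\epsilon}|\nabla\phi|^2+\int\chi\phi^2\Big)\qquad\text{for }0\leq\epsilon\leq1,
\end{equation}
and such that
\begin{equation}\label{P2}
\int\chi\phi^2\leq C_P\int_\Omega|\nabla\phi|^2
\end{equation}
whenever the trace of $\phi\in W^{1,2}(\Omega)$ vanishes on a subset of $D$ of measure at least $1$.

\begin{proposition}\label{trace}
Let $(X_i^m,g_i)$ be closed connected manifolds that contain $\Omega$ as a coordinate domain. Assume that $g_i\to g_\infty$ in $C^\infty_{\rm loc}(\Omega)$, where $g_\infty$ is a smooth metric on $\overline\Omega$. Assume also that there are $C_0>0$ and $\epsilon_i\to0$ with
\begin{equation}\label{coer}
\int_{\Omega_{\epsilon_i}}|\nabla\phi|^2\leq C_0\,Q_{g_i}(\phi)+\frac1{2C_P}\int\chi\phi^2\qquad\text{for all }\phi\in W^{1,2}(X_i).
\end{equation}
Then $Q_{g_i}$ has a smooth positive minimizer $\psi_i$ under the constraint $\int\chi\psi_i^2=1$, and the numbers $\lambda_i=Q_{g_i}(\psi_i)$ are bounded. A subsequence of $\psi_i$ converges in $C^\infty_{\rm loc}(\Omega)$ to a positive function $\psi\in W^{1,2}(\Omega)$. The set $Z\subset D$ on which the trace of $\psi$ vanishes has measure less than $1$.
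\end{proposition}

\begin{proof}
By \eqref{coer}, for large $\Lambda$ the form $Q_{g_i}(\phi)+\Lambda\int\chi\phi^2$ is at least $\int\chi\phi^2$. Its first eigenfunction has no zeros, so the form is positive definite. Hence $\psi_i$ exists, and
\begin{equation}\label{EL}
(L_{g_i}\psi_i)\,dv_{g_i}=\lambda_i\chi\psi_i\,dv_{g_0}.
\end{equation}
The numbers $\lambda_i$ are bounded below by \eqref{coer}, and bounded above by using a fixed test function in $C_c^\infty(\Omega)$. By \eqref{coer} and \eqref{P1}, the functions $\psi_i$ are bounded in $W^{1,2}(\Omega_{\epsilon_i})$. Interior estimates and the strong maximum principle give the limit $\psi>0$. We suppose that $|Z|\geq1$ and derive a contradiction.

{\it Step 1: Positivity.} Let $\phi_i\to\phi$ weakly in $W^{1,2}_{\rm loc}(\Omega)$, where $Q_{g_i}(\phi_i)$ is bounded and $0\leq\phi\leq C\psi$. Then $\phi\in W^{1,2}(\Omega)$ by \eqref{coer}, and its trace vanishes on $Z$. Passing to the limit in \eqref{coer} and using \eqref{P2}, we obtain
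\begin{equation}\label{lsc}
\int_\Omega|\nabla\phi|^2\leq2C_0\liminf_iQ_{g_i}(\phi_i).
\end{equation}
For $\phi_i=\psi_i$ this shows that $\lambda_i>0$ for large $i$. By \eqref{EL}, the metric $\psi_i^{4/(n-1)}g_i$ then has nonnegative scalar curvature.

{\it Step 2: Potentials of small balls.} Let $x_0\in D$ be a density point of $Z$. We use affine coordinates $y$ centred at $x_0$ in which $g_\infty(x_0)$ is Euclidean and $\{s>0\}$ is the upper half-space $\R^m_+$. Let $B_0$ be the closed unit ball with centre $y_0=(0,\dots,0,3)$, and let $B=rB_0$ with $r>0$ small. Define $\phi_i$ by
\[
\phi_i=1\ \text{ on }B,\qquad L_{g_i}\phi_i=0\ \text{ on }X_i\setminus B .
\]
In the metric $\psi_i^{4/(n-1)}g_i$, this is a Dirichlet problem for $\phi_i/\psi_i$ to which the maximum principle applies. Hence $\phi_i$ exists, it minimizes $Q_{g_i}$ among the functions equal to $1$ on $B$, and
\[
0<\phi_i\leq\psi_i/\min_B\psi_i .
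\]
Comparison with a cut-off function gives $\limsup_iQ_{g_i}(\phi_i)\leq Cr^{m-2}$, with $C$ independent of $r$. A subsequence of $\phi_i$ converges to a function $\phi^r$, smoothly on compact subsets of $\Omega\setminus\operatorname{int}B$. By Step 1, the trace of $\phi^r$ vanishes on $Z$ and $\int_\Omega|\nabla\phi^r|^2\leq Cr^{m-2}$.

{\it Step 3: Blow-up.} The functions $y\mapsto\phi^r(ry)$ have bounded Dirichlet integrals and equal $1$ on $B_0$. Along a sequence $r\to0$ they converge to a function $\phi^0$. The convergence is weak in $W^{1,2}$ on bounded parts of $\R^m_+$, and smooth on compact subsets of $\R^m_+\setminus\operatorname{int}B_0$. The limit is harmonic outside $B_0$ and has finite Dirichlet integral. Its trace on $\partial\R^m_+$ is zero, because traces converge in $L^2_{\rm loc}$ and $x_0$ is a density point of $Z$. By the Sobolev inequality, $\phi^0\in L^{2m/(m-2)}$.

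Extend $(\phi^0-|y-y_0|^{1-n})_+$ by zero from $\R^m_+\setminus B_0$ to $\R^m$. This function is subharmonic and lies in $L^{2m/(m-2)}$, so it vanishes. Thus $\phi^0\leq|y-y_0|^{1-n}$ outside $B_0$, and the two functions are not identical. By the Hopf lemma, the radial derivative satisfies $\partial_{\rm rad}\phi^0<1-n$ on $\partial B_0$.

Now consider the scalar-flat manifolds $(X_i\setminus\operatorname{int}B,\ r^{-2}\phi_i^{4/(n-1)}g_i)$. Along a diagonal sequence, their boundary metrics converge smoothly to the unit round metric. By \eqref{conf}, their mean curvatures converge uniformly to
\[
-n-\tfrac{2n}{n-1}\,\partial_{\rm rad}\phi^0>n .
\]
This contradicts Lemma \ref{ball}.
\end{proof}

\section{On the extension of functions across a flat face}\label{extension}

In this section, we prove Theorem \ref{wall}. We begin with the test functions. Let $F^0\colon\R^m\to[0,1]$ be smooth and positive exactly on $(-1,1)^m$. The other functions depend on a small parameter $t>0$, which will be fixed in terms of $n$ only. Let $\zeta\in C_c^\infty((-2,2))$ be even with $\zeta=1$ on $[-1,1]$.

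\begin{lemma}\label{test}
For $1\leq j\leq n$ and $0<t\leq1$ there is $F^j\in C_c^\infty((-2,2)^m)$, even in $s$, such that $F^j(x,0)=tx_j$ on $[-1,1]^n$, $\|F^j\|_{C^3}\leq C(n)t$, and
\[
h^j:=\dv\frac{\nabla F^j}{\sqrt{1+|\nabla F^j|^2}}=O(s^{2m+2}).
\]
\end{lemma}

\begin{proof}
Set $F^j=\zeta(s)\sum_{l=0}^{m+1}a_l(x)s^{2l}$ with $a_0=tx_j\zeta(x_1)\cdots\zeta(x_n)$. Then $h^j$ is even in $s$. For $l\leq m$, its Taylor coefficient of order $2l$ is
\[
(2l+2)(2l+1)(1+|\nabla a_0|^2)^{-1/2}a_{l+1}
\]
plus a smooth function of the $2$-jets of $a_0,\dots,a_l$ that vanishes when these jets do. We define $a_1,\dots,a_{m+1}$ recursively by setting these coefficients equal to zero. Each $a_l$ is smooth in $(t,x)$, vanishes for $t=0$, and is supported in the support of $a_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{wall}]
We take $t$ so small that $|\nabla F^j|\leq\frac12$ for $j\geq1$. One more smallness condition is imposed in Step 3. If the theorem fails for these functions, there are closed connected manifolds $(X_i,g_i)\supset K$ with $\s_{g_i}\geq0$ and $g_i\to g_0$ in $C^\infty(K)$, and positive numbers $\kappa_i\to0$, such that
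\[
\|g_i-g_0\|_{C^0(K)}<\kappa_i,\qquad e_{g_i}(F^j,K)<\kappa_i\quad(0\leq j\leq n).
\]
Choose extensions $\tilde F^j_i$ for which the integral defining $e_{g_i}$ is less than $\kappa_i$. By truncation we may assume $0\leq\tilde F_i^0\leq1$. Put $\epsilon_i=\kappa_i^{1/(2m+2)}$. In Steps 1 to 3 we fix $j\geq1$ and drop it from the notation.

{\it Step 1: Graphs that are almost horizontal outside $K$.} The vector field $Y=\nabla F/\sqrt{1+|\nabla F|^2}$ is tangent to the bottom face of $K$ and vanishes near the other faces. Hence $\int_Kh=0$, and $\int_Khu=-\int_K\langle Y,\nabla u\rangle$ for Lipschitz functions $u$. On $K$ we set
\[
h_i'=\big(1-\zeta(s/\epsilon_i)\big)h+b_i\chi ,
\]
where $b_i\in\R$ is determined by $\int_Kh_i'=0$. By Lemma \ref{test}, we have $|h_i'-h|\leq C\kappa_i$, and $h_i'\to h$ in $C^1(K)$ and in $C^\infty_{\rm loc}(\Omega)$. Define $h_i\in C^\infty(X_i)$ by $h_i\,dv_{g_i}=h_i'\,dv_{g_0}$ on $K$ and $h_i=0$ elsewhere. Then $h_i$ vanishes outside $\Omega_{\epsilon_i}$, and $|dh_i|\leq C(n)t$ for large $i$. Since $h_i'-h$ has mean zero, the Poincar\'e inequality gives
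\[
\Big|\int_{X_i}h_iu\,dv_{g_i}+\int_K\langle Y,\nabla u\rangle\Big|\leq C\kappa_i\int_K|\nabla u| .
\]

Choose $\tau_i\in(0,1]$ with $\tau_i\int_{X_i}\tilde F_i^2\,dv_{g_i}\leq\kappa_i$. Let $u_i$ be the function given by Lemma \ref{graph} for $h_i$ and $\tau_i$. The inequality $J(u_i)\leq J(\tilde F_i)$ yields
\[
\int_{X_i\setminus K}\Big(\sqrt{1+|du_i|^2}-1\Big)dv_{g_i}+\int_KR_i\leq C\kappa_i\Big(1+\int_K|\nabla u_i|\Big),
\]
where
\begin{align*}
R_i&=\sqrt{1+|\nabla u_i|^2}-\sqrt{1+|\nabla F|^2}-\langle Y,\nabla(u_i-F)\rangle\\
&\geq c\min\big\{|\nabla(u_i-F)|,\ |\nabla(u_i-F)|^2\big\}.
\end{align*}
It follows first that $\int_K|\nabla u_i|$ is bounded, and then that
\begin{equation}\label{small}
\int_{X_i\setminus K}\Big(\sqrt{1+|du_i|^2}-1\Big)dv_{g_i}\leq C\kappa_i,\qquad\int_K|\nabla(u_i-F)|\leq C\sqrt{\kappa_i}=C\epsilon_i^{m+1}.
\end{equation}

{\it Step 2: Regularity.} We claim that
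\begin{equation}\label{grad}
\sup_{\Omega_{\epsilon_i}}|\nabla(u_i-F)|\to0 .
\end{equation}
Let $q_i\in\Omega_{\epsilon_i}$ with $q_i\to q$. The ball of radius $\epsilon_i$ about $q_i$ lies in $K$. Consider the functions $y\mapsto\epsilon_i^{-1}u_i(q_i+\epsilon_iy)$ on the unit ball, with their mean values subtracted. By \eqref{small}, they converge in $W^{1,1}$ to the linear function $\langle\nabla F(q),y\rangle$. Thus their graphs converge as varifolds to a hyperplane of multiplicity one. The rescaled ambient metrics converge smoothly to the Euclidean one. The mean curvatures of the rescaled graphs are $O(\epsilon_i)$, because $|h_i+\tau_iu_i|\leq2\sup|h_i|$. By Allard's regularity theorem \cite{Al}, the graphs converge in $C^1$ near the origin. This proves \eqref{grad}.

The equation for $u_i$ is therefore uniformly elliptic on $\Omega_{\epsilon_i}$. Interior estimates give $du_i\to dF$ in $C^\infty_{\rm loc}(\Omega)$.

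{\it Step 3: Weighted Hessian bounds.} Let $\tilde g_i=g_i+du_i^2$. For large $i$ we have $\frac12g_0\leq\tilde g_i\leq2g_0$ on $\Omega_{\epsilon_i}$. By \eqref{stab} and \eqref{P1},
\[
\int_{X_i}\big(2|d\phi|^2_{\tilde g_i}+|A_i|^2\phi^2\big)dv_{\tilde g_i}\leq Q_{\tilde g_i}(\phi)+C(n)t\Big(\int_{\Omega_{\epsilon_i}}|\nabla\phi|^2+\int\chi\phi^2\Big).
\]
If $t$ is small in terms of $n$, the gradient term on the right can be absorbed, and \eqref{coer} holds for $\tilde g_i$. This fixes $t$. Now Proposition \ref{trace} applies with $g_\infty=g_0+dF^2$. Restoring the index $j$, we obtain positive functions $\psi_i^j$ on $X_i$ with
\begin{equation}\label{hess}
\int_{X_i}\Big(|d\psi_i^j|^2_{\tilde g_i^j}+|A_i^j|^2(\psi_i^j)^2\Big)dv_{\tilde g_i^j}\leq C .
\end{equation}
They converge in $C^\infty_{\rm loc}(\Omega)$ to functions $\psi^j\in W^{1,2}(\Omega)$. The trace of each $\psi^j$ vanishes only on a set of measure less than $1$.

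{\it Step 4: A function that almost vanishes outside $K$.} Let $\beta\colon\R\to[0,1]$ be smooth, supported in $[t/2,2t]$, with $\beta(t)=1$. Set
\[
\eta_i=\prod_{j=1}^n\beta\big(|du_i^j|_{g_i}\big)\min\{\psi_i^j,1\},\qquad G_i=\eta_i\tilde F_i^0 .
\]
On $\{\eta_i>0\}$ we have $t/2\leq|du_i^j|\leq2t$ for all $j$. On this set the metrics $\tilde g_i^j$ are uniformly equivalent to $g_i$, and $\big|d|du_i^j|\big|\leq C|A_i^j|$. Hence \eqref{hess} gives
\[
\int_{X_i}|d\eta_i|^2\,dv_{g_i}\leq C .
\]
By \eqref{small}, the volume of $E_i=\{\eta_i>0\}\setminus K$ tends to zero. Therefore
\[
\int_{X_i\setminus K}|dG_i|\,dv_{g_i}\leq\int_{E_i}\big(|d\eta_i|+|d\tilde F_i^0|\big)dv_{g_i}\leq C\operatorname{vol}(E_i)^{1/2}+\operatorname{vol}(E_i)+\kappa_i\to0 .
\]
Moreover, $G_i$ vanishes on $K\setminus\overline\Omega$ and is bounded in $W^{1,2}(\Omega)$. Thus, with $C$ independent of $\epsilon\in(0,1)$,
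\begin{equation}\label{upper}
\limsup_i\int_{X_i\setminus\Omega_\epsilon}|dG_i|\,dv_{g_i}\leq C\sqrt\epsilon .
\end{equation}
On $\Omega$, the functions $G_i$ converge locally uniformly to
\[
G=F^0\prod_{j=1}^n\beta(|\nabla F^j|)\min\{\psi^j,1\}\in W^{1,2}(\Omega).
\]
On $(-1,1)^n\times\{0\}$ we have $F^0>0$ and $|\nabla F^j|=t$. This cube has measure $2^n>n$. Hence the trace of $G$ is positive on a subset of it of positive measure.

{\it Step 5: Following the fibres.} Consider $u_i=(u_i^1,\dots,u_i^n)\colon X_i\to\R^n$ and $D_\epsilon=[-1,1]^n\times\{\epsilon\}$. If $\epsilon$ is small and $i$ is large in terms of $\epsilon$, the restriction of $u_i$ to $D_\epsilon$ is $C^1$-close to $x\mapsto tx$. It is then injective, with Jacobian at least $t^n/2$.

Let $q$ be a point in the relative interior of $D_\epsilon$ such that $u_i(q)$ is a regular value of $u_i$. Since $X_i$ is closed, the component of the fibre through $q$ is a circle. It crosses $\partial\Omega_\epsilon$ transversally at $q$. We follow it from $q$ out of $\overline{\Omega_\epsilon}$ until it first returns, at a point $q'\in\partial\Omega_\epsilon$. We have $q'\neq q$, because the circle arrives at $q$ from within $\Omega_\epsilon$. By injectivity $q'\notin D_\epsilon$, so $G_i(q')=0$. Consequently,
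\[
G_i(q)\leq\int_{u_i^{-1}(u_i(q))\setminus\Omega_\epsilon}|dG_i|\,d\mathcal H^1
\]
for almost every $q\in D_\epsilon$. By Sard's theorem and the coarea formula,
\[
\frac{t^n}2\int_{D_\epsilon}G_i\leq\int_{X_i\setminus\Omega_\epsilon}|dG_i|\,|du_i^1\wedge\dots\wedge du_i^n|\,dv_{g_i}\leq(2t)^n\int_{X_i\setminus\Omega_\epsilon}|dG_i|\,dv_{g_i}.
\]
In the last step we used that $dG_i=0$ almost everywhere on $\{\eta_i=0\}$. With \eqref{upper} we get $\int_{D_\epsilon}G\leq C\sqrt\epsilon$. As $\epsilon\to0$, the left side tends to the integral of the trace of $G$, which is positive. This is a contradiction.
\end{proof}

\section{Conformal factors that separate points}\label{factors}

In this section, we show that fill-ins for certain conformal factors would violate Theorem \ref{wall}. The mechanism is that a fill-in of $e^{2Tf}\gamma$ provides an approximate extension of $f$ with energy $O(T^{-2})$. The same then holds for every Lipschitz function of $f$. We choose $f$ so that these approximate all functions.

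\begin{definition}
Let $U\subset\Sigma$ be open and nonempty. A function $f\in C^0(\Sigma)$ {\it separates} $U$ if every $F\in C_c^0(U)$ is a limit in $L^1(\Sigma)$ of functions $\Phi\circ f$ with $\Phi\colon\R\to\R$ Lipschitz.
\end{definition}

By truncation, one can always take $|\Phi|\leq\sup|F|$.

\begin{lemma}\label{baire}
The functions that separate $\Sigma$ are dense in $C^0(\Sigma)$. Moreover, every nonempty open set $U$ is separated by some $f\leq0$ that vanishes outside $U$.
\end{lemma}

\begin{proof}
For the first claim, let $U=\Sigma$ and $\mathcal X=C^0(\Sigma)$. For the second, let $\mathcal X$ be the closed subset of nonpositive functions that vanish outside $U$. Given $F\in C_c^0(U)$ and $\eta>0$, consider the set of $f\in\mathcal X$ with $\|\Phi\circ f-F\|_{L^1}<\eta$ for some Lipschitz $\Phi$. This set is open in $\mathcal X$.

It is also dense. Choose finitely many disjoint compact sets $E_l\subset U$ of small diameter that fill $U$ up to small measure, and choose points $x_l\in E_l$. Any given element of $\mathcal X$ is then uniformly close to some $f\in\mathcal X$ that takes pairwise distinct nonzero constant values $c_l$ on the sets $E_l$. For this $f$, take $\Phi$ with $\Phi(0)=0$, $\Phi(c_l)=F(x_l)$ and $|\Phi|\leq\sup|F|$.

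Now let $F$ run through a countable $L^1$-dense subset of $C_c^0(U)$, let $\eta=1,\frac12,\frac13,\dots$, and apply Baire's theorem.
\end{proof}

\begin{proposition}\label{key}
Let $(N^m,k)$ be compact and connected with $\partial N=\Sigma\sqcup\Sigma'$, where $\Sigma'$ may be empty. Let $\gamma$ be the induced metric on $\Sigma$, and let $\alpha\geq0$ be such that $Q_k(\phi)-2\alpha\int_\Sigma\phi^2\,d\sigma_\gamma$ is positive definite. Let $w_i\in C^\infty(\Sigma)$ and $T_i\to\infty$ be such that $w_i/T_i$ converges uniformly to a function $f$ that separates some $U\subset\Sigma$. Then there is no sequence of compact manifolds $(M_i,g_i)$ with $\partial M_i=\Sigma\sqcup\Sigma'$ and $\s_{g_i}\geq0$ that satisfies the following conditions.
\begin{itemize}
\item[(a)] On $\Sigma$ the induced metric is $e^{2w_i}\gamma$, and $H_{g_i}\geq-\alpha e^{-w_i}$.
\item[(b)] On $\Sigma'$ the induced metric is conformal to that of $k$, and $H_{g_i}\geq0$.
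\item[(c)] There is a Lipschitz function $\theta_i\colon M_i\to[0,1]$, equal to $1$ on $\Sigma$ and to $0$ on $\Sigma'$, with $|d\theta_i|^2\leq\s_{g_i}/i$.
\end{itemize}
\end{proposition}

If $\Sigma'$ is empty, then (c) holds with $\theta_i=1$.

\begin{proof}
Suppose that such a sequence exists. We discard the closed components of $M_i$, so that $X_i=M_i\cup N$ is closed and connected. Let $N_\epsilon$ be the set of points of $N$ at distance at least $\epsilon$ from $\Sigma$, and let $\Sigma_\epsilon$ be the hypersurface at distance $\epsilon$.

{\it Step 1: Closed manifolds of nonnegative scalar curvature.} Write $g_i=z_i^{4/(n-1)}\bar g_i$, where $\bar g_i$ induces the same boundary metric as $k$ and $H_{\bar g_i}+H_k=0$. On $\Sigma$ we have $z_i=e^{(n-1)w_i/2}$, and hence $H_{g_i}z_i^{-2}\,d\sigma_{g_i}\geq-\alpha\,d\sigma_\gamma$. Since $Q_{\bar g_i}(\phi)=Q_{g_i}(\phi/z_i)$, we get
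\begin{equation}\label{sum}
Q_{\bar g_i}(\phi)+Q_k(\phi)\geq\int_{M_i}\Big(|d(\phi/z_i)|^2+\s_{g_i}(\phi/z_i)^2\Big)dv_{g_i}+c\|\phi\|^2_{W^{1,2}(N)}.
\end{equation}
Lemma \ref{glue} gives smooth metrics $g_i'$ on $X_i$. We choose them equal to $k$ at all points of $N$ at distance more than $1/i$ from $\partial N$.

Take a boundary chart $\overline\Omega\subset N$ with $\overline\Omega\cap\partial N=\overline D\subset U$. By \eqref{sum}, Proposition \ref{trace} applies to $g_i'$. Let $v_i$ be the minimizers. As $Q_{g_i'}(v_i)>0$, it follows from \eqref{EL} that
\[
\hat g_i=v_i^{4/(n-1)}g_i'
\]
has nonnegative scalar curvature. Set $\xi_i=v_i/z_i$ on $M_i$. Since $Q_{g_i'}(v_i)$ is bounded, \eqref{sum} and the Sobolev trace inequality give
\begin{equation}\label{bounds}
\int_{M_i}\big(|d\xi_i|^2+\s_{g_i}\xi_i^2\big)dv_{g_i}+\|v_i\|^2_{W^{1,2}(N)}+\int_\Sigma v_i^p\,d\sigma_\gamma\leq C .
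\end{equation}
A subsequence of $v_i$ converges to some $v\in W^{1,2}(N)$, both in $L^2(N)$ and smoothly on compact subsets of the interior. There $v$ is positive. By Proposition \ref{trace}, the trace of $v$ is positive on a subset of $U$ of positive measure.

{\it Step 2: Extensions of small cost.} Let $F\in C^\infty(N)$ be such that $F|_{\partial N}$ has compact support in $U$. We claim that
\begin{equation}\label{ins}
\lim_{\epsilon\to0}\ \limsup_i\ e_{\hat g_i}(F,N_\epsilon)=0 .
\end{equation}
Let $\eta>0$. Since $f$ separates $U$ and $v^p\in L^1(\Sigma)$, we can choose a bounded Lipschitz function $\Phi$, and then $f_1\in C^\infty(N)$, with
\[
\int_\Sigma|\Phi\circ f-F|\,v^p\,d\sigma_\gamma<\eta,\qquad\operatorname{Lip}(\Phi)\,\|f_1-f\|_{C^0(\Sigma)}<\eta .
\]
Put $\mu_i=\frac{2}{(n-1)T_i}$ and define a piecewise Lipschitz function on $X_i$ by
\[
F_i=\begin{cases}
\theta_i\,\Phi(-\mu_i\log\xi_i)&\text{on }M_i,\\
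\Phi(f_1-\mu_i\log v_i)&\text{on }N\setminus N_\epsilon,\\
F&\text{on }N_\epsilon .
\end{cases}
\]
It is continuous across $\Sigma'$ and may jump across $\Sigma$ and $\Sigma_\epsilon$. We remove the jumps by linear interpolation in arbitrarily thin layers inside $N\setminus N_\epsilon$. The function $a\mapsto\sqrt{1+a^2}-1$ is $1$-Lipschitz and at most $a^2$. Therefore
\begin{equation}\label{cost}
e_{\hat g_i}(F,N_\epsilon)\leq\int_{X_i\setminus N_\epsilon}|dF_i|^2_{\hat g_i}\,dv_{\hat g_i}+\int_{\Sigma\cup\Sigma_\epsilon}|\text{jump of }F_i|\,d\sigma_{\hat g_i}.
\end{equation}
We estimate the four contributions with the help of \eqref{conf}, \eqref{bounds} and the uniform equivalence of $g_i'$ and $\bar g_i\cup k$. Below, $C'$ may depend on $\Phi$ and $f_1$, while $C$ does not.

The contribution of $M_i$ is at most
\[
C'\int_{M_i}\big(\mu_i^2|d\xi_i|^2+\xi_i^2|d\theta_i|^2\big)dv_{g_i}\leq C'(\mu_i^2+1/i)\to0 .
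\]
The contribution of $N\setminus N_\epsilon$ is at most $C'\int_{N\setminus N_\epsilon}(v_i^2+\mu_i^2|dv_i|^2)\,dv_k$. As $i\to\infty$, this converges to $C'\int_{N\setminus N_\epsilon}v^2\,dv_k$, which tends to zero with $\epsilon$.

On $\Sigma$ we have $-\mu_i\log\xi_i=w_i/T_i-\mu_i\log v_i$. So for large $i$ the jump across $\Sigma$ is at most $\operatorname{Lip}(\Phi)\,|w_i/T_i-f_1|\leq2\eta$, and it contributes at most $C\eta$.

As $i\to\infty$, the contribution of $\Sigma_\epsilon$ converges to $\int_{\Sigma_\epsilon}|\Phi\circ f_1-F|\,v^p\,d\sigma_k$. The restrictions of $v$ to $\Sigma_\epsilon$ converge in $L^p$ to its trace as $\epsilon\to0$. Hence this integral tends to
\[
\int_\Sigma|\Phi\circ f_1-F|\,v^p\,d\sigma_\gamma\leq C\eta .
\]
Since $\eta$ was arbitrary, \eqref{ins} follows from \eqref{cost}.

{\it Step 3: Blow-up.} For almost every $x_0\in\Sigma$ we have
\begin{equation}\label{leb}
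r^{-m}\int_{B_r(x_0)\cap N}|v-v(x_0)|^2\,dv_k\to0\qquad(r\to0),
\end{equation}
where $v(x_0)$ is the value of the trace, see \cite[Sections 4.8 and 5.3]{EG}. Choose such a point $x_0\in U$ with $v(x_0)>0$. Take boundary coordinates $(x,s)$, $s\geq0$, centred at $x_0$, in which $v(x_0)^{4/(n-1)}k$ is Euclidean at the origin. For $\kappa\in(0,1)$ and small $r>0$, set
\[
\iota(x,s)=(rx,\,r(s+\kappa)).
\]
This embeds $K$ into the interior of $N$. As $i\to\infty$, the metrics $r^{-2}\iota^*\hat g_i$ converge in $C^\infty(K)$ to $r^{-2}\iota^*(v^{4/(n-1)}k)$. Near $x_0$ we have $L_kv=0$. By \eqref{leb} and interior estimates, the limit metrics therefore converge to $g_0$ in $C^\infty(K)$ as $r\to0$, for fixed $\kappa$.

Let $F^0,\dots,F^n$ be the functions of Theorem \ref{wall}, and set $F_r^j=rF^j\circ\iota^{-1}$. For small $r$ these are smooth functions on $N$ to which \eqref{ins} applies. Their gradients are bounded independently of $r$ and $\kappa$. Outside $\iota(K)$ they are supported in $S=[-2r,2r]^n\times[0,\kappa r]$. For small $\epsilon$, scaling gives
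\[
e_{r^{-2}\hat g_i}(F^j,K)=r^{-m}e_{\hat g_i}(F_r^j,\iota(K))\leq r^{-m}e_{\hat g_i}(F_r^j,N_\epsilon)+Cr^{-m}\int_Sv_i^2\,dv_k .
\]
Using \eqref{ins} and then \eqref{leb}, we find
\[
\limsup_{r\to0}\ \limsup_i\ e_{r^{-2}\hat g_i}(F^j,K)\leq C\kappa\qquad(0\leq j\leq n),
\]
with $C$ independent of $\kappa$. We choose $\kappa$ small, then $r$ small, and then $i$ large. The closed manifold $(X_i,r^{-2}\hat g_i)$ now contradicts Theorem \ref{wall}.
\end{proof}

\section{Nonexistence of mean convex fill-ins}\label{proofs}

In this section, we prove Theorems \ref{main} and \ref{sphere}. For Theorem \ref{main}, the manifold $N$ required in Proposition \ref{key} will be built from one of the hypothetical fill-ins. Additional boundary components are handled by stacking many copies of a fill-in.

\begin{lemma}\label{cob}
Let $\gamma$ be a fillable metric on $\Sigma$ whose scalar curvature is positive somewhere. Then there is a compact connected manifold $P$ with $\partial P=\Sigma\sqcup\Sigma$, $\s>0$ and $H\geq0$ that induces the same metric $e^{2w}\gamma$ on both boundary components, where $|w|\leq1$.
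\end{lemma}

\begin{proof}
Let $(M,g)$ be a connected manifold as in the definition of fillability. We first achieve $\s>0$ and $H\geq0$ while changing the boundary metric only by a conformal factor close to $1$.

If $\s_g$ and $H_g$ do not both vanish identically, then $Q_g$ is positive definite. We use the conformal factor $1+t\phi_1$, where $\phi_1>0$ is a first eigenfunction of $Q_g$ with respect to $L^2(M)$ and $t>0$ is small.

If both vanish, the Gauss equation gives $\s_\gamma\leq-2\Ric(\nu,\nu)$, so $g$ is not Ricci-flat. We use Bourguignon's deformation \cite{KW}. Let $g_t=g-t\omega\Ric_g$, where $\omega\geq0$ is supported in the interior and $\omega\Ric_g\not\equiv0$. The first eigenvalue of $Q_{g_t}$ vanishes at $t=0$ and has derivative $\operatorname{vol}(M)^{-1}\int\omega|\Ric_g|^2>0$ there. For small $t>0$ we change $g_t$ conformally by its first eigenfunction, normalized to be close to $1$.

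If $M$ has boundary components other than $\Sigma$, let $P$ be the double of $M$ along them, using Lemma \ref{bh}. Otherwise let $P$ be the interior connected sum of two copies of $M$, with the metric of \cite{GL,SY79}.
\end{proof}

\begin{lemma}\label{finite}
Let $w_i\in C^\infty(\Sigma)$ and $T_i\to\infty$ be such that $w_i/T_i$ converges uniformly to a function $f$ that separates some open set. Assume that each $e^{2w_i}\gamma$ has positive scalar curvature somewhere. Then only finitely many of these metrics are fillable.
\end{lemma}

\begin{proof}
Otherwise we may assume that all of them are fillable. Lemma \ref{cob} gives manifolds $P_i$ with boundary metrics $e^{2w_i'}\gamma$, where $|w_i'-w_i|\leq1$. We take $N=P_1$ and $\alpha=0$. Relative to the boundary metric of $N$, the logarithmic conformal factors are $w_i'-w_1'$, and $(w_i'-w_1')/T_i\to f$.

Put both ends of $P_i$ into the form given by Lemma \ref{bh}, and let $M_i$ be a chain of $l_i$ copies of the result. Its scalar curvature has a positive lower bound that does not depend on $l_i$. Fix a smooth function $P_i\to[0,1]$ that equals $1$ on one end and $0$ on the other. From it we build a function $\theta_i$ on $M_i$ that drops by $1/l_i$ on each copy. For fixed $i$, we have $\sup|d\theta_i|\to0$ as $l_i\to\infty$. Thus (a), (b) and (c) of Proposition \ref{key} hold if $l_i$ is large enough, which is a contradiction.
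\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(i) Choose a nonempty open set $U'$ with closure in $U$. By Lemma \ref{baire}, there is $f\leq0$ that vanishes outside $U'$ and separates $U'$. Choose nonpositive $w_i\in C_c^\infty(U)$ with $w_i/i\to f$ uniformly. Since $f\not\equiv0$, we may assume that each $w_i$ is negative at some point. There we add a bump function with small support, small height and very negative Laplacian at its maximum. This keeps the properties above and makes the scalar curvature of $e^{2w_i}\gamma$ positive at that point. By Lemma \ref{finite}, we can take $w=w_i$ for large $i$.

(ii) Let $\mathcal O$ be the set of all $f\in C^0(\Sigma)$ for which an $\epsilon$ as in the statement exists. It is open. By Lemma \ref{baire}, it suffices to show that $\mathcal O$ contains every $f$ that separates $\Sigma$. Suppose that such an $f$ is not in $\mathcal O$. Then there are fillable metrics $e^{2w_i}\gamma$ and $T_i\to\infty$ with $w_i/T_i\to f$. By Lemma \ref{finite}, their scalar curvature is nonpositive for large $i$, that is,
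\[
2(n-1)\Delta w_i+(n-1)(n-2)|dw_i|^2\geq\s_\gamma .
\]
It follows that $y_i=e^{nw_i}/\|e^{nw_i}\|_{L^2}$ satisfies $\Delta y_i\geq-Cy_i$. Hence $y_i$ is bounded in $W^{1,2}(\Sigma)$, and a subsequence converges in $L^2$ to a function of norm $1$. Since $w_i/T_i\to f$ uniformly, the limit vanishes outside the set $\{f=\max f\}$. So this set has positive measure. But $f$ separates $\Sigma$, so every continuous function is almost everywhere constant on this set. This is impossible.
\end{proof}

For Theorem \ref{sphere}, we call a complete connected manifold with compact boundary {\it asymptotically flat} if the complement of a compact set is a finite union of exterior regions of $\R^m$ on which $|\partial^l(g-g_0)|=O(|y|^{-q-l})$ for $l\leq2$ and some $q>0$.

\begin{proof}[Proof of Theorem \ref{sphere}]
Fix $\alpha'\in(\alpha,n)$ and let $(N,k)$ be the Euclidean unit ball. The form
\[
Q_k(\phi)-2\alpha'\int_{S^n}\phi^2=\tfrac{4n}{n-1}\int_N|d\phi|^2+2(n-\alpha')\int_{S^n}\phi^2
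\]
is positive definite. Choose $w_i$ as in the proof of Theorem \ref{main}(i). By Proposition \ref{key}, there is $w=w_i$ such that no compact manifold with $\s\geq0$ has boundary $(S^n,e^{2w}\gamma)$ and $H\geq-\alpha'e^{-w}$. This settles the compact case.

Suppose that an asymptotically flat manifold with $\s\geq0$ has this boundary and $H\geq-\alpha e^{-w}$. We cut off its ends along large coordinate spheres. These have $H>0$, and after rescaling their metrics are $C^2$-close to the round one. On the resulting compact manifold, solve $L_g\phi=1$ with zero boundary values. For small $t>0$, the conformal factor $1+t\phi$ gives $\s>0$ and leaves the boundary metric unchanged. It keeps $H>0$ on the coordinate spheres and $H\geq-\alpha'e^{-w}$ on the original boundary.

Each coordinate sphere bounds a ball with $\s>0$ and $H>0$, namely a small perturbation of a round spherical cap smaller than a hemisphere. We attach these balls by Lemma \ref{bh}. This produces a compact manifold of the kind we have just excluded.
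\end{proof}

\begin{remark}
The proofs proceed by compactness. They give no explicit bound for the size of $w$ or $T$ in Theorem \ref{main}. It would be interesting to have such a bound, and to know whether the conformal factor in part (i) can be chosen $C^0$-small.
\end{remark}

\end{document}
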